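\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathfrak M}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tc}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Extremes of the free field on an arbitrary network]{The extremes of the Gaussian free field\\ on an arbitrary network}
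\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two features of variable speed branching Brownian motion are shared by the Gaussian free field on every finite network. First, the expected maximum is given, with the sharp constant, by the concave hull formula of the generalised random energy model, applied to the entropy of balls defined by the Green function. The error is uniform over all networks. For free fields this turns the majorising measure theorem into an asymptotic identity. It also gives a formula, in terms of effective resistances, for the cover time of any graph whose cover time is much larger than its hitting time. Second, every limit of extremal processes of free fields with diverging centring is a Cox cluster process with exponential intensities. Neither result makes any assumption on the geometry.
\end{abstract}

\maketitle

\section{Introduction}

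A network consists of a finite set $V$, an additional vertex $o$ called the ground, and conductances $c_{xy}=c_{yx}\ge0$ that make $V\cup\{o\}$ connected. Functions on $V$ are extended by zero at $o$, and
\[
\DD(f,g)=\sum_{\{x,y\}}c_{xy}\,(f(x)-f(y))(g(x)-g(y)).
\]
The Gaussian free field is the random vector $(\phi_v)_{v\in V}$ with density proportional to $e^{-\DD(\phi,\phi)/2}$. Its covariance $G$ is the Green function, and $R(x,y)=\E(\phi_x-\phi_y)^2$ is the effective resistance. Multiples of a free field, and restrictions to subsets of $V$, are again free fields.

On a tree, $\phi$ is a branching random walk. Derrida's generalised random energy models (GREM) are of this kind. So is, given its genealogy, the variable speed branching Brownian motion (BBM) of Derrida and Spohn \cite{DS}. Two facts stand out in the theory of these models. The leading order of the maximum is determined by the concave hull of the speed function \cite{CCP,BK,FZ}. The extremal process, where it has been constructed, is a Poisson cluster process with a random exponential intensity. This was shown in \cite{ABK,ABBS} for standard BBM, and by Bovier and Hartung for two speeds \cite{BH1} and for weak correlations \cite{BH2}. For further speed functions see \cite{MZ,ABGH,Xie}.

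The motivation given in \cite{BH1} is that these models should indicate what to expect from correlated fields in general. For free fields this has been confirmed one geometry at a time. Examples are the leading order in two dimensions \cite{BDG}, the extremal process in two and more dimensions \cite{BL,CCH}, and the maximum in planar random environments \cite{SZ}. On a general network, the best geometric description of the maximum that we know of is the majorising measure theorem of Fernique and Talagrand \cite{Tal}. It determines $\E\max\phi$ up to a universal factor, and through it Ding, Lee and Peres \cite{DLP} determined the cover time of any graph up to a universal factor. The expected maximum can be approximated algorithmically \cite{Meka}, but to our knowledge no formula with the correct constant was available. We give such a formula, and we describe the structure of all limiting extremal processes.

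\subsection{Results}

Consider BBM with variance $\sigma_1^2$ until time $bt$ and $\sigma_2^2$ from then until time $t$, where $b\sigma_1^2+(1-b)\sigma_2^2=1$. To leading order its maximum is \cite{FZ,BH1}
\begin{equation}\label{twospeed}
\sqrt2\,t\quad\text{if }\sigma_1\le\sigma_2,\qquad \sqrt2\,t\,(b\sigma_1+(1-b)\sigma_2)\quad\text{if }\sigma_1>\sigma_2 .
\end{equation}
Both values solve one variational problem. Call $I:(0,\infty)\to[0,\infty]$ a \emph{profile} if it is nonincreasing and vanishes for large arguments. Call $f\ge0$ \emph{admissible} for $I$ if $\frac12\int_r^\infty f^2\le I(r)$ for all $r>0$, and set
\begin{equation}\label{Gamma}
\Gamma[I]=\sup\Big\{\int_0^\infty f(r)\,dr:\ f\text{ admissible for }I\Big\}.
\end{equation}
Here $r$ is the variance that a path has still to accumulate, $f$ is its slope, and $e^{I(r)}$ is the number of branches available at that stage. For bounded $I$ the value is $\int_0^\infty\sqrt{2|\check I'|}$, where $\check I$ is the greatest convex minorant of $I$. This is the concave hull formula of \cite{BK} in inverse coordinates. If $I(r)$ is the time at which the remaining variance equals $r$, it gives \eqref{twospeed}.

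A network has no genealogy, but it has profiles. For a probability measure $\mu$ on $V$ and $y\in V$, let
\begin{equation}\label{profile}
B(y,r)=\{v\in V:\ G(y,v)\ge G(y,y)-r\},\qquad I^\mu_y(r)=\log\frac1{\mu(B(y,r))}.
\end{equation}
On a tree, $B(y,r)$ is the set of descendants of an ancestor of $y$. Define
\[
\Gamma^*=\inf_\mu\max_{y\in V}\Gamma[I_y^\mu],\qquad
\Gamma_*=\sup_\mu\sum_{y\in \supp\mu}\mu(y)\,\Gamma[I_y^\mu].
\]
We write $M=\E\max_{v\in V}\phi_v$ and $\Delta=\max_{x,y\in V}R(x,y)$. Our main result is the following.

\begin{theorem}\label{main}
For every $\e>0$ there is $C_\e<\infty$ such that, for every network,
\begin{equation}\label{maineq}
|M-\Gamma^*|+|M-\Gamma_*|\le\e M+C_\e\sqrt\Delta .
\end{equation}
\end{theorem}

The fluctuations of $\max_v\phi_v$ relative to any one $\phi_{v_0}$ are at most of order $\sqrt\Delta$. So along any sequence of networks with $M/\sqrt\Delta\to\infty$, the maximum is $(1+o(1))\Gamma^*$ in probability.

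\begin{remark}
The theorem is false for general Gaussian vectors. For $N^{-1/2}\langle g,v\rangle$, with $v\in\{-1,1\}^N$ and $g$ standard Gaussian, $M=\sqrt{2N/\pi}$. By Hoeffding's inequality, $f(r)=\sqrt{2N(1-r)_+}$ is admissible for the profiles of the uniform measure. Hence $\Gamma_*\ge\frac23\sqrt{2N}>1.18\,M$.
\end{remark}

Let $\tc$ and $\thit$ be the maximal expected cover and hitting times of simple random walk on a finite connected graph with edge set $E$. We give all edges unit conductance and ground any one vertex.

\begin{corollary}\label{cover}
For every $\e>0$ there is $C_\e<\infty$ such that, for every finite connected graph,
\begin{equation}\label{covereq}
\big|\tc-|E|\,(\Gamma^*)^2\big|\le\e\,\tc+C_\e\,\thit .
\end{equation}
If the graph is vertex-transitive with $n$ vertices, then $\Gamma^*$ may be replaced by $\Gamma[I]$, where
\begin{equation}\label{transitive}
I(r)=\log\frac n{\#\{v:R(y,v)\le2r\}} .
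\end{equation}
In particular, vertex-transitive graphs with $n\to\infty$ attain Matthews' bound, $\tc\sim\thit\log n$, if and only if, for every $\alpha\in(0,1)$, resistance balls of radius $\alpha\max R$ have at most $n^{\alpha+o(1)}$ vertices.
\end{corollary}

The last condition is the analogue of a speed function lying below the diagonal. On the two-dimensional torus of side $N$, for instance, $R(y,v)=\frac1\pi\log(1+|y-v|)+O(1)$. So $I$ is linear up to bounded errors, and \eqref{covereq} returns the value $\frac4\pi N^2\log^2N$ of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}.

We turn to the extremal process. Let $\MM$ be the space of point measures on $\R$ with finitely many atoms in each half-line $(a,\infty)$. Convergence in $\MM$ is tested against bounded continuous functions that vanish near $-\infty$. Let $\MM_0$ consist of the measures whose largest atom is at $0$.

\begin{theorem}\label{cox}
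Let $\phi^{(n)}$ be the free fields of a sequence of networks, which may be random. Suppose that $m_n\to\infty$ and that
\[
\EE_n=\sum_v\delta_{\phi^{(n)}_v-m_n}
\]
converges in law in $\MM$ to $\EE$. Then there is a random finite measure $\nu$ on $(0,\infty)\times\MM_0$ such that $\EE$ has the law of
\begin{equation}\label{Pi}
\Pi_\nu=\sum_{k,j}\delta_{z_k+\Lambda^{(k)}_j}.
\end{equation}
Here, given $\nu$, the triples $(z_k,\theta_k,\Lambda^{(k)})$ form a Poisson point process with intensity $\theta e^{-\theta z}dz\,\nu(d\theta,d\Lambda)$, and the $\Lambda^{(k)}_j$ are the atoms of $\Lambda^{(k)}$.
\end{theorem}

\begin{remark}
In \cite{BH1}, for $\sigma_1<\sigma_2$, the measure $\nu$ is a multiple of the limit of the McKean martingale, times $\delta_{\sqrt2}$, times the law of the cluster. In general several exponents occur: take two independent families of i.i.d.\ variables with different variances whose maxima are at the same height. Since multiples of free fields are free fields, the theorem covers all normalisations $a_n(\phi_v-b_n)$ with $a_nb_n\to\infty$. It applies to subsequential limits. It does not assert tightness, which fails for some networks.
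\end{remark}

\subsection{Outline of the proof}

Both theorems rest on the fact that truncating a function lowers its Dirichlet energy. In Section 2 we deduce from this that truncated Green functions form uniformly precompact families. This substitutes for the Harnack inequality, which a general network does not satisfy. It implies that any $n$ vertices can be split into $n^{o(1)}$ pieces, on each of which $G$ is close to the covariance of a regular tree. Section 3 treats the functional $\Gamma$ and proves a covering inequality. In Section 4 we fix the law of the location of the maximum, which makes such a splitting almost free of cost, and obtain Theorem \ref{main} on a single scale. The scales are added up in Section 5. In Section 6 we use truncated Green functions to move clusters of extremal points independently of each other, and arrive at an auxiliary Poisson cluster process. Section 7 passes to the limit and proves Theorem \ref{cox}.

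Several ideas are borrowed. Extracting large trees by growing balls comes from metric Ramsey theory \cite{BLMN}, which was linked to majorising measures in \cite{MN}. In a general metric space, subsets that are almost ultrametric may have only logarithmic size \cite{BLMN}. Maxima with a prescribed location go back to Fernique \cite{Fer}, and the minimax step of Section 5 has a counterpart in \cite{BDOS}. The use of barycentres in Section 2, and of shifts by functions of the overlap in Section 6, was suggested by Panchenko's proof of ultrametricity \cite{Pan}. Cluster structure is derived from invariance properties, in a different way, in \cite{BL}.

Throughout, $C$ denotes universal constants, and subscripts indicate dependence on parameters.

\section{Trees inside a network}

Write $G_y=G(\cdot,y)$, so that $\DD(G_y,f)=f(y)$. We use some standard facts \cite{LP}. The resistance $R$ is a metric, and diameters always refer to it. Moreover,
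\begin{equation}\label{holder}
|f(x)-f(y)|^2\le R(x,y)\,\DD(f,f).
\end{equation}
By the maximum principle, $G\ge0$, and a positive combination of $G_{y_1},\dots,G_{y_K}$ is maximal at one of the $y_k$. In particular $G(x,y)\le G(y,y)$. Applied to $G_y+G_{y'}$, the principle gives
\begin{equation}\label{twopoint}
G(y,v)\wedge G(y',v)\ge q,\quad G(y,y)\vee G(y',y')\le q+L\quad\Longrightarrow\quad G(y,y')\ge q-L .
\end{equation}
Comparing edge by edge, we have for $p\ge0$
\begin{equation}\label{trunc}
\DD(G_y\wedge p,G_y\wedge p)\le\DD(G_y\wedge p,G_y)\le p .
\end{equation}
Finally, set
\[
d(y,v)=G(y,y)-G(y,v)=\tfrac12\big(R(y,v)+G(y,y)-G(v,v)\big),
\]
so that $B(y,r)=\{v:d(y,v)\le r\}$. The function $d$ is nonnegative and satisfies the triangle inequality, and $d(y,v)+d(v,y)=R(y,v)$. Hence $d(y,v)$ and $|G(y,y)-G(v,v)|$ are at most $R(y,v)$.

The key geometric fact is the following.

\begin{lemma}\label{compact}
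For every $\delta\in(0,1)$ there is $N=N(\delta)$ with the following property. Let $q\in\R$, $L>0$, $v\in V$ and $X=\{x:G(x,x)\le q+L\}$. Then $\{y\in X:G(y,v)\ge q\}$ can be partitioned into at most $N$ parts such that, for $y,y'$ in the same part and all $x\in X$,
\begin{equation}\label{compacteq}
G(x,y)\ge q\quad\Longrightarrow\quad G(x,y')\ge q-\delta L .
\end{equation}
\end{lemma}

\begin{proof}
By scaling, $L=1$. Let $A$ be the set to be partitioned. Put $T(s)=(s\vee(q-1))\wedge q$ and
\[
\rho(y,y')=\max_{x\in X}\big|T(G(x,y))-T(G(x,y'))\big| .
\]
We show that among any $N(\delta)$ points of $A$, two are at $\rho$-distance at most $\delta/2$. A maximal separated set then yields a partition into at most $N$ parts of $\rho$-diameter at most $\delta$, which gives \eqref{compacteq}.

Choose $\eta>0$ with $\sqrt{32\eta}+2\eta\le\delta/2$, and an integer $K\ge2/\eta$. By \eqref{twopoint}, $G$ takes values in $[q-1,q+1]$ on $A\times A$. By Ramsey's theorem, if $N$ is large in terms of $\eta$ and $K$, any $N$ points of $A$ include $y_1,\dots,y_K$ with
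\[
p\le G(y_k,y_l)\le p+\eta\qquad\text{for all }k\neq l,
\]
where $p\ge(q-1)\vee0$ is the smallest of these values. Let $u=K^{-1}\sum_kG_{y_k}$. Then
\[
u(y_k)\le p+\eta+\frac{q+1-p}{K}\le p+2\eta .
\]
So $\DD(u,u)\le p+2\eta$, and by the maximum principle $q\le u(v)\le p+2\eta$.

The function $a_k=G_{y_k}\wedge p$ equals $p$ at every $y_l$, so $\DD(a_k,u)=p$. With \eqref{trunc} we get
\[
\DD(a_k-u,a_k-u)\le p-2p+(p+2\eta)=2\eta .
\]
Thus $a_1-a_2$ has energy at most $8\eta$, and it vanishes at $y_1$ and $y_2$.

Let $x\in X$. If $G(x,y_1)$ and $G(x,y_2)$ are both below $q-1$, then $x$ does not contribute to $\rho(y_1,y_2)$. Otherwise $R(x,y_i)\le4$ for $i=1$ or $2$, and \eqref{holder} gives $|a_1(x)-a_2(x)|\le\sqrt{32\eta}$. Since $p\ge q-2\eta$, we have $0\le T(s)-T(s\wedge p)\le2\eta$ for all $s$. Hence $\rho(y_1,y_2)\le\sqrt{32\eta}+2\eta\le\delta/2$.
\end{proof}

Let $J\ge1$ be an integer and $\eta=1/J$. Suppose that a set $A$ carries increasingly coarse partitions $\QQ_0,\dots,\QQ_J$, where $\QQ_0$ consists of the singletons and $\QQ_J=\{A\}$. Let $\QQ_j(y)$ be the cell containing $y$, and let $j(y,v)=\min\{j:v\in\QQ_j(y)\}$. We call $A$ an \emph{$\eta$-tree} if these partitions can be chosen so that, for each $j$, all cells of $\QQ_j$ have the same size, and
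\begin{equation}\label{etatree}
|d(y,v)-\eta\,j(y,v)|\le2\eta\qquad\text{for all }y,v\in A .
\end{equation}

\begin{proposition}\label{trees}
Every set of $n$ vertices of diameter at most $1$ can be partitioned into at most $C_J\,n^{\eta}$ $\eta$-trees.
\end{proposition}

\begin{proof}
We show that every nonempty subset $A$ of the given set contains an $\eta$-tree of size at least $|A|/K$, where $K=C_Jn^{\eta/2}(1+\log n)^J$. Removing such trees one after another exhausts the set in at most $1+K\log n$ steps.

At the cost of a factor $J+1$ we may assume that $s\le G(y,y)<s+\eta$ on $A$, for some $s$. Let $q_j=s-j\eta$, $\kappa=2J^2$ and $N=N(\eta/(3\kappa))$.

\emph{Step 1: one level.} Let $q\in\{q_1,\dots,q_J\}$. We claim that $A$ has a subset of size at least $N^{-\kappa}n^{-1/\kappa}|A|$ with a partition such that $G\ge q-\eta$ within cells and $G<q$ between different cells.

Call $x,y\in A$ adjacent if $G(x,y)\ge q$. Every point is adjacent to itself. Pick $y_0\in A$, and let $A_k$ be the set of points within $k$ steps of $y_0$. We show by induction on $k<\kappa$ that $A_k$ splits into at most $N^{k+1}$ parts such that, for $y,y'$ in the same part and $x\in A$,
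\begin{equation}\label{induction}
G(x,y)\ge q\quad\Longrightarrow\quad G(x,y')\ge q-(k+1)\eta/\kappa .
\end{equation}
This is trivial for $k=0$. If it holds for $k$, then $A_{k+1}$ is covered by at most $N^{k+1}$ sets of the form $\{x\in A:G(x,y')\ge q'\}$, where $q'=q-(k+1)\eta/\kappa$. Since $G(x,x)\le q'+3$ on $A$, we can apply Lemma \ref{compact} with $L=3$ to each of these sets. This gives \eqref{induction} for $k+1$.

Taking $x=y$ in \eqref{induction} shows that $G\ge q-\eta$ within each part. Since $|A_\kappa|\le n$, there is $k<\kappa$ with $|A_{k+1}|\le n^{1/\kappa}|A_k|$. Keep the largest part of $A_k$ as a cell, remove $A_{k+1}$ from $A$, and repeat with the remaining points. No two of the kept cells are adjacent, and the claim follows.

\emph{Step 2: all levels.} Apply Step 1 successively for $q_1,\dots,q_J$, each time to the subset just obtained. We lose a factor $N^{\kappa J}n^{\eta/2}$ and get partitions $\QQ_1,\dots,\QQ_J$. Within cells of $\QQ_j$ we have $G\ge q_j-\eta$, and between them $G<q_j$. So each cell of $\QQ_j$ lies in a cell of $\QQ_{j+1}$. The partition $\QQ_J$ is trivial, because $G\ge s-1=q_J$ on $A\times A$. If $j(y,v)=j\ge1$, then $(j-1)\eta\le d(y,v)\le(j+2)\eta$, which gives \eqref{etatree}.

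\emph{Step 3: equal sizes.} Proceed through $j=1,\dots,J$, the cells of $\QQ_{j-1}$ being already of equal size. Group the cells of $\QQ_j$ by the integer part $i$ of the binary logarithm of their number of subcells. Keep the group with the most points, and keep $2^i$ subcells in each of its cells. Each round costs a factor of at most $2(1+\log_2n)$.
\end{proof}

\section{Entropy profiles}

We collect the properties of $\Gamma$ that we need. Clearly $\Gamma$ is monotone.

\begin{lemma}\label{props}
Let $I$ and $I'$ be profiles, and let $a,c>0$.
\begin{itemize}
\item[(i)] $\Gamma[I(\cdot/c)]=\sqrt c\,\Gamma[I]$ and $\Gamma[I+I']\le\Gamma[I]+\Gamma[I']$.
\item[(ii)] If $I\le H$ for a constant $H$, then $\int_0^af\le\sqrt{2aH}$ for every admissible $f$. Hence $\Gamma[I]\le\Gamma[I(\cdot+a)]+\sqrt{2aH}$ and $\Gamma[H\one_{(0,a)}]\le\sqrt{2aH}$.
\item[(iii)] If $I$ is finite and vanishes on $[D,\infty)$, and $r_j=2^{-j}D$, then
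\[
\tfrac14\sum_{j\ge1}\sqrt{r_jI(r_j)}\le\Gamma[I]\le2\sum_{j\ge1}\sqrt{r_jI(r_j)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The scaling in (i) is a change of variables. For subadditivity, let $f$ be admissible for $I+I'$ and, without loss of generality, bounded. Put
\[
F(r)=\tfrac12\int_r^\infty f^2,\qquad F_2(r)=\sup_{s\ge r}\,(F(s)-I(s))_+,\qquad F_1=F-F_2 .
\]
Then $F_1\le I$ and $F_2\le I'$. Since $F$ and $I$ are nonincreasing, $0\le F_2(r)-F_2(r')\le F(r)-F(r')$ for $r<r'$. So $F_i(r)=\frac12\int_r^\infty f_i^2$ for functions $f_i\ge0$ with $f_1^2+f_2^2=f^2$, and thus $f\le f_1+f_2$.

Part (ii) and the upper bound in (iii) follow from the Cauchy--Schwarz inequality. For the lower bound let $a_j=I(r_j)-I(r_{j-1})$, and set $f=\sqrt{2a_j/r_{j+1}}$ on $(r_{j+1},r_j]$ for $j\ge1$. This $f$ is admissible, and $\int f=\sum_j\sqrt{r_ja_j}$. Now use $\sqrt{I(r_j)}\le\sum_{i\le j}\sqrt{a_i}$ and sum the geometric series.
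\end{proof}

The next lemma says that, seen from its own typical points, a measure has almost the smallest profile. In a general metric space one would have to double the radii, and the sharp constant would be lost.

\begin{lemma}\label{besic}
Let $\e\in(0,1)$. Let $\pi$ and $\mu$ be probability measures on $V$, where $\supp\pi$ has diameter at most $D$. Then there are profiles $e_y$, $y\in\supp\pi$, such that
\[
I^\pi_y\le I^\mu_y\Big(\frac{\cdot}{1+\e}\Big)+e_y\qquad\text{and}\qquad\sum_y\pi(y)\,\Gamma[e_y]\le C_\e\sqrt D .
\]
\end{lemma}

\begin{proof}
Let $a=\sqrt{1+\e}$ and $0<r\le D$. We first show that
\begin{equation}\label{besiceq}
\sum_{y\in\supp\pi}\pi(y)\,\frac{\mu(B(y,r))}{\pi(B(y,ar))}\le C_\e\frac Dr .
\end{equation}
By linearity we may take $\mu=\delta_v$. Divide $\{y\in\supp\pi:d(y,v)\le r\}$ into at most $C_\e D/r$ classes, in each of which $s\le G(y,y)<s+(a-1)r/2$ for some $s$. Apply Lemma \ref{compact} to each class with $q=s-r$, $L=2r$ and $\delta=(a-1)/4$. Taking $x=y$ in \eqref{compacteq} shows that $d(y,y')\le ar$ within each part. So each part contributes at most $1$ to the sum, which proves \eqref{besiceq}.

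Let $Z_j(y)$ be the ratio in \eqref{besiceq} at $r=\rho_j=Da^{-j}$, and put $Z=\sum_{j\ge0}a^{-2j}Z_j$. Then $\int Z\,d\pi\le C_\e$. For $r\ge D$ we have $I_y^\pi(r)=0$. For $r<D$, choose $j$ with $a\rho_j\le r<a^2\rho_j$. Then
\[
I_y^\pi(r)\le I^\pi_y(a\rho_j)\le I^\mu_y\Big(\frac r{1+\e}\Big)+\log^+Z(y)+2\log\frac{2D}r .
\]
Let $e_y(r)$ be the sum of the last two terms for $r<D$, and zero otherwise. By Lemma \ref{props}, $\Gamma[e_y]\le\sqrt{2D\log^+Z(y)}+C\sqrt D$, and the claim follows.
\end{proof}

We abbreviate
\[
\Phi(\pi)=\sum_{y\in\supp\pi}\pi(y)\,\Gamma[I^\pi_y],\qquad S(\pi)=\sum_{y\in\supp\pi}\pi(y)\sqrt{\log(1/\pi(y))} .
\]
In the setting of Lemma \ref{besic}, Lemma \ref{props} gives
\begin{equation}\label{Phibounds}
\Phi(\pi)\le\sqrt{2D}\,S(\pi),\qquad\Phi(\pi)\le(1+\e)\int\Gamma[I^\mu_y]\,\pi(dy)+C_\e\sqrt D .
\end{equation}
We also note that, for positive weights $w(y)$ of total mass at most one,
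\begin{equation}\label{kraft}
S(\pi)\le1+\sum_y\pi(y)\sqrt{\log(1/w(y))} .
\end{equation}
Indeed, $\sqrt{\log(1/\pi)}\le\sqrt{\log(1/w)}+\sqrt{w/\pi}$, and $\int\sqrt{w/\pi}\,d\pi\le1$.

\section{Maxima with a prescribed location}

For a probability measure $\pi$ on $V$, let
\[
W(\pi)=\sup\E\,\phi_Y,
\]
where the supremum is over all couplings of $\phi$ with a random vertex $Y$ of law $\pi$. For another centred Gaussian vector $\psi$ we write $W^\psi$. The function $W$ is nonnegative and concave, and $M=\max_\pi W(\pi)$. More generally, $\E\max(\phi+b)=\max_\pi\{W(\pi)+\int b\,d\pi\}$ for every function $b$. Taking for $-b$ a supergradient of $W$ at $\pi$, within the simplex over $\supp\pi$, we obtain
\begin{equation}\label{dual}
W(\pi)=\min_b\Big\{\E\max_{y\in\supp\pi}(\phi_y+b_y)-\int b\,d\pi\Big\}.
\end{equation}

We use two classical facts. The Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT} says that, among Gaussian vectors with the same means, larger variances of all increments give a larger expected maximum. By \eqref{dual} they also give a larger $W$. Gaussian concentration \cite[Chapter 5]{BLM} says that if $\xi+\E\max$ is the maximum of Gaussian variables with arbitrary means and variances at most $D$, then
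\begin{equation}\label{subg}
\E e^{\lambda\xi}\le e^{\lambda^2D/2}\qquad\text{for all }\lambda\in\R .
\end{equation}
If variables $\xi_i$ satisfy \eqref{subg} and $Y$ is a random index with law $p$, then Jensen's inequality gives $e^{\lambda\E[\xi_i|Y=i]}\le e^{\lambda^2D/2}/p(i)$. Optimising in $\lambda$ yields
\begin{equation}\label{select}
|\E\,\xi_Y|\le\sqrt{2D}\,S(p).
\end{equation}

We write $\pi_A$ for $\pi$ conditioned on $A$.

\begin{lemma}\label{chain}
Let $\PP$ be a partition of $\supp\pi$ into cells of diameter at most $D$. Choose $y_A\in A$ for each cell, and let $\bar\pi=\sum_A\pi(A)\delta_{y_A}$. Then
\[
\Big|W(\pi)-W(\bar\pi)-\sum_{A\in\PP}\pi(A)W(\pi_A)\Big|\le\sqrt{2D}\,S(\bar\pi).
\]
\end{lemma}

\begin{proof}
Given $b$, let $\beta_A=\E\max_A(\phi+b)$, and define $\xi_A$ by
\[
\max_A(\phi+b)=\phi_{y_A}+\beta_A+\xi_A .
\]
Then $\xi_A$ satisfies \eqref{subg}, and $\beta_A\ge W(\pi_A)+\int b\,d\pi_A$.

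For the upper bound on $W(\pi)$, choose $b$ on each cell so that the last inequality is an equality. If $Y$ has law $\pi$ and $A$ is its cell, then $\phi_Y\le\phi_{y_A}+\beta_A+\xi_A-b_Y$. Take expectations and use \eqref{select}.

For the lower bound, let $b$ be optimal for $\pi$ in \eqref{dual}. For any random cell $A$ such that $y_A$ has law $\bar\pi$,
\[
W(\pi)+\int b\,d\pi\ge\E\,[\phi_{y_A}+\beta_A+\xi_A].
\]
Use \eqref{select} again and optimise over the coupling.
\end{proof}

Next we need the classical formula for the GREM \cite{CCP,BK} with a uniform error. Let $A$ be an $\eta$-tree with $n$ points, and let $H_j=\log|\QQ_j|$. Define the profile $I_A$ to be $H_j$ on $[j\eta,(j+1)\eta)$ for $j<J$, and zero on $[1,\infty)$. Attach independent $N(0,\eta)$ variables $X_{j,Q}$ to the cells $Q\in\QQ_j$, $j<J$. Put $X_j(y)=X_{j,\QQ_j(y)}$ and $\psi_y=\sum_{j<J}X_j(y)$.

\begin{lemma}\label{grem}
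$0\le\Gamma[I_A]-\E\max_A\psi\le\sqrt{\eta\log n}+C_J$.
\end{lemma}

\begin{proof}
Averaging $f$ over the intervals of length $\eta$ shows that $\Gamma[I_A]$ is the maximum of $\eta\sum_jf_j$ subject to $\eta\sum_{i\ge j}f_i^2\le2H_j$ for all $j$.

Let $Y$ be the maximiser of $\psi$, and let $f_i=\E X_i(Y)/\eta$. As $y$ varies, $\sum_{i\ge j}f_iX_i(y)$ runs through $e^{H_j}$ centred Gaussian variables of variance $s^2=\eta\sum_{i\ge j}f_i^2$. At $y=Y$ its expectation is $s^2$. Hence $s^2\le s\sqrt{2H_j}$. So $f$ satisfies the constraints, and $\E\max\psi=\eta\sum_jf_j\le\Gamma[I_A]$.

Conversely, let $f\ge0$ be optimal, and let $Z$ count the $y$ with $X_i(y)\ge\eta f_i$ for all $i$. Since $\eta f_i^2\le2\log n$, we have
\[
p_i=\P(X_i(y)\ge\eta f_i)\ge\frac{e^{-\eta f_i^2/2}}{C(1+\sqrt{\log n})}.
\]
There are at most $n^2e^{-H_j}$ pairs with $j(y,v)=j$. Therefore, with $H_J=0$,
\[
\frac{\E Z^2}{(\E Z)^2}\le\sum_{j=0}^Je^{-H_j}\prod_{i=j}^{J-1}p_i^{-1}\le K,\qquad\text{where } K=C_J(1+\log n)^{J/2}.
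\]
Thus $\P(\max\psi\ge\Gamma[I_A])\ge1/K$. By \eqref{subg} with $D=1$, this forces $\Gamma[I_A]-\E\max\psi\le\sqrt{2\log K}$, which is at most $\sqrt{\eta\log n}+C_J$.
\end{proof}

We can now compare $W$ and $\Phi$ on a single scale.

\begin{proposition}\label{single}
For every $\e>0$ and every $\pi$ whose support has diameter at most $D$,
\[
|W(\pi)-\Phi(\pi)|\le\sqrt D\,\big(\e S(\pi)+C_\e\big).
\]
\end{proposition}

\begin{proof}
By scaling, $D=1$. Fix $J$ and let $\eta=1/J$.

\emph{Step 1: trees.} Let $A$ be an $\eta$-tree with $n$ points and diameter at most $1$. Let $\rho$ be a probability measure on $A$ with $e^{-\eta}\le n\rho(y)\le e^\eta$. We show that
\begin{equation}\label{ontree}
|W(\rho)-\Phi(\rho)|\le C\sqrt{\eta\log n}+C_J .
\end{equation}
We have $\E(\psi_y-\psi_v)^2=2\eta\,j(y,v)$, and by \eqref{etatree} this differs from $R(y,v)$ by at most $4\eta$. So if we add i.i.d.\ $N(0,2\eta)$ variables to either of $\phi$ and $\psi$, its increments dominate those of the other. Hence $|W(\rho)-W^\psi(\rho)|\le2\sqrt{\eta\log n}$.

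The maximiser of $\psi$ is uniform on $A$, and $\rho$ dominates $e^{-\eta}$ times the uniform measure. By concavity and positivity of $W^\psi$,
\[
e^{-\eta}\,\E\max\psi\le W^\psi(\rho)\le\E\max\psi\le\sqrt{2\log n}.
\]
Together with Lemma \ref{grem}, this gives $|W(\rho)-\Gamma[I_A]|\le C\sqrt{\eta\log n}+C_J$.

On the other hand, \eqref{etatree} shows that, for $y\in A$,
\[
I_y^\rho(\cdot+2\eta)\le I_A+\eta\one_{(0,1)},\qquad I_A(\cdot+2\eta)\le I_y^\rho+\eta\one_{(0,1)} .
\]
Both $I_y^\rho$ and $I_A$ are bounded by $\log n+1$. By Lemma \ref{props}, $|\Gamma[I_y^\rho]-\Gamma[I_A]|\le C\sqrt{\eta\log n}+C$. This proves \eqref{ontree}.

\emph{Step 2: general measures.} For integers $\ell\ge0$, let
\[
V_\ell=\{y:\ \ell\le J\log(1/\pi(y))<\ell+1\}.
\]
Then $\log|V_\ell|\le\log(1/\pi(y))+1$ for $y\in V_\ell$. By Proposition \ref{trees}, $V_\ell$ splits into at most $C_J|V_\ell|^\eta$ $\eta$-trees. Let $\PP$ be the resulting partition of $\supp\pi$, and define $\bar\pi$ as in Lemma \ref{chain}. Give each cell in $V_\ell$ the weight $w$ defined by $1/w=(\ell+1)(\ell+2)C_J|V_\ell|^\eta$. The weights sum to at most one, and $\log(1/w)\le2\eta\log(1/\pi(y))+C_J$ for $y$ in the cell. By \eqref{kraft},
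\begin{equation}\label{cheap}
S(\bar\pi)\le\sqrt{2\eta}\,S(\pi)+C_J .
\end{equation}

By \eqref{select}, $0\le W(\bar\pi)\le\sqrt2\,S(\bar\pi)$. So Lemma \ref{chain} gives
\[
\Big|W(\pi)-\sum_A\pi(A)W(\pi_A)\Big|\le3S(\bar\pi).
\]
For $y\in A$ we have $I^\pi_y\le I^{\pi_A}_y+\log(1/\pi(A))\one_{(0,1)}$. This gives the first inequality in
\[
\Phi(\pi)-\sqrt2\,S(\bar\pi)\le\sum_A\pi(A)\Phi(\pi_A)\le\Phi(\pi)+\sqrt2\,\eta\,S(\pi)+C_J .
\]
The second follows from \eqref{Phibounds}, applied to the pair $(\pi_A,\pi)$ with $\e=\eta$. Finally, each $\pi_A$ satisfies \eqref{ontree}, and $\sum_A\pi(A)\sqrt{\log|A|}\le S(\pi)+1$. Altogether $|W(\pi)-\Phi(\pi)|\le C\sqrt\eta\,S(\pi)+C_J$, and we take $J$ large.
\end{proof}

\section{The order of the maximum}

The error term $\e\sqrt\Delta\,S(\pi)$ in Proposition \ref{single} can be much larger than $M$. We remove it by treating blocks of scales separately. The result is the following refinement of Theorem \ref{main}.

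\begin{theorem}\label{allscales}
For every $\e>0$, every network and every probability measure $\pi$ on $V$,
\[
|W(\pi)-\Phi(\pi)|\le\e\,\Phi(\pi)+C_\e\sqrt\Delta .
\]
\end{theorem}

We may assume $\Delta>0$. Fix an integer $L\ge1$. For $a\in\{0,\dots,L-1\}$, consider the scales $\delta_k=2^{a+1-kL}\Delta$, $k\ge0$. We use increasingly fine partitions $\PP_k$ of $\supp\pi$, with $\PP_0$ trivial, such that the cells of $\PP_k$ have diameter at most $\delta_k/2$. For large $k$ the cells are singletons. Put
\[
\ell_k(y)=\log\frac1{\pi(\PP_k(y))},\qquad T(y)=\sum_{k\ge1}\sqrt{\delta_k\ell_k(y)} .
\]
All errors at the boundaries between blocks will be bounded by $T$.

\begin{lemma}\label{offset}
One can choose $a$ and $(\PP_k)$ such that $\int T\,d\pi\le\frac CL\big(\Phi(\pi)+\sqrt\Delta\big)$.
\end{lemma}

\begin{proof}
Fix $a$ and $k\ge1$, and let $r=\delta_k/32$. Divide $\supp\pi$ into at most $1+\Delta/r$ classes, in each of which $s\le G(y,y)<s+r$ for some $s$. Within a class, choose a centre $y_1$ that maximises $\pi(B(y_1,r))$. Form the cell of all $y$ in the class for which $B(y,r)$ meets $B(y_1,r)$. Remove this cell and repeat.

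By \eqref{twopoint}, with $q=s-r$ and $2r$ in place of $L$, each $y$ is within resistance $8r$ of its centre. So the cells have diameter at most $\delta_k/2$. The balls around the centres of one class are disjoint. Hence the weights $w_k=\pi(B(y_1,r))/(1+\Delta/r)$ of all the cells sum to at most one. By the choice of the centres, the cell of $y$ satisfies
\[
\log(1/w_k)\le I^\pi_y(\delta_k/32)+\log(1+32\Delta/\delta_k).
\]
Let $\PP_k$ be the common refinement of the first $k$ of these partitions. Apply \eqref{kraft} to its cells, with the products of the weights. Since $\sum_{k\ge i}\sqrt{\delta_k}\le4\sqrt{\delta_i}$, we obtain
\[
\int T\,d\pi\le C\sum_{k\ge1}\sqrt{\delta_k}\,\Big(\int\sqrt{I_y^\pi(\delta_k/32)}\,\pi(dy)+\sqrt{\log(1+32\Delta/\delta_k)}\Big).
\]
As $a$ and $k\ge1$ vary, $\delta_k$ takes each value $2^{-j}\Delta$, $j\ge0$, exactly once. By Lemma \ref{props}(iii), the sum over $a$ of the right-hand side is at most $C(\Phi(\pi)+\sqrt\Delta)$. Take the best $a$.
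\end{proof}

\begin{proof}[Proof of Theorem \ref{allscales}]
Let $\e\in(0,1)$. Choose a representative in every cell. For $A\in\PP_k$, let $\bar\pi_A$ be the image of $\pi_A$ under the map $y\mapsto\bar y$ that sends $y$ to the representative of $\PP_{k+1}(y)$. Note that
\[
\sum_{A\in\PP_k}\pi(A)S(\bar\pi_A)\le\int\sqrt{\ell_{k+1}}\,d\pi .
\]
Apply Lemma \ref{chain} in each cell, with $D=\delta_{k+1}/2$, and sum over $k$. Since $W$ vanishes on point masses, the sum telescopes. Then apply Proposition \ref{single} to each $\bar\pi_A$, with $D=\delta_k$ and accuracy $2^{-L/2}$. This gives
\begin{equation}\label{Wsum}
\Big|W(\pi)-\sum_{k\ge0}\sum_{A\in\PP_k}\pi(A)\Phi(\bar\pi_A)\Big|\le2\int T\,d\pi+C_L\sqrt\Delta .
\end{equation}

It remains to compare the double sum with $\Phi(\pi)$. For given $y$ and $k$, write $A=\PP_k(y)$ and $\bar I_k=I^{\bar\pi_A}_{\bar y}$. The double sum equals $\int\sum_k\Gamma[\bar I_k]\,\pi(dy)$. We have $|d(y,v)-d(\bar y,\bar v)|\le\delta_{k+1}$ for $v\in A$, and therefore
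\begin{equation}\label{sandwich}
I_y^{\pi_A}(\cdot+\delta_{k+1})\le\bar I_k,\qquad\bar I_k(\cdot+\delta_{k+1})\le I^{\pi_A}_y,\qquad\bar I_k\le\ell_{k+1}\one_{(0,\delta_k)} .
\end{equation}

\emph{Lower bound.} Let $f$ be admissible for $I_y^\pi$. It vanishes beyond $\delta_0$. Restrict $f$ to $(\delta_{k+1},\delta_k]$ and shift it to the left by $\delta_{k+1}$. By \eqref{sandwich} and the inequality $I_y^\pi\le I_y^{\pi_A}+\ell_k$, the result is admissible for $\bar I_k+\ell_k\one_{(0,\delta_k)}$. By Lemma \ref{props},
\[
\int_{\delta_{k+1}}^{\delta_k}f\le\Gamma[\bar I_k]+\sqrt{2\delta_k\ell_k}.
\]
Summing over $k$, and using $\ell_0=0$, we get
\begin{equation}\label{lower}
\Gamma[I^\pi_y]\le\sum_k\Gamma[\bar I_k]+\sqrt2\,T(y).
\end{equation}

\emph{Upper bound.} Let $\tilde I=I_y^\pi(\cdot/(1+\e))$. Since $\PP_k(y)\subset B(y,\delta_k/2)$, we have $\tilde I(\delta_k)\le\ell_k$. Define the profiles
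\[
\tilde I_k(r)=\big(\tilde I(r\vee\delta_{k+1})-\tilde I(\delta_k)\big)_+ .
\]
Let $e_{k,y}$ be the profiles given by Lemma \ref{besic} for the pair $(\pi_A,\pi)$, with $D=\delta_k$. By \eqref{sandwich},
\[
\bar I_k(\cdot+2\delta_{k+1})\le\tilde I_k+\ell_k\one_{(0,\delta_k)}+e_{k,y}.
\]
Lemma \ref{props} then gives
\[
\Gamma[\bar I_k]\le\Gamma[\tilde I_k]+\sqrt{2\delta_k\ell_k}+\Gamma[e_{k,y}]+2\sqrt{\delta_{k+1}\ell_{k+1}} .
\]
If $f_k$ is admissible for $\tilde I_k$ for each $k$, then $\sum_kf_k\one_{(\delta_{k+1},\delta_k]}$ is admissible for $\tilde I$, because the constraints telescope. Moreover, $f_k$ vanishes beyond $\delta_k$, and $\int_0^{\delta_{k+1}}f_k\le\sqrt{2\delta_{k+1}\ell_{k+1}}$. So $\sum_k\Gamma[\tilde I_k]\le\Gamma[\tilde I]+\sqrt2\,T(y)$, and hence
\begin{equation}\label{upper}
\sum_k\Gamma[\bar I_k]\le(1+\e)\Gamma[I_y^\pi]+5T(y)+\sum_k\Gamma[e_{k,y}].
\end{equation}
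The $\pi$-integral of the last sum is at most $C_\e\sum_k\sqrt{\delta_k}\le C_{\e,L}\sqrt\Delta$.

Combining \eqref{Wsum}, \eqref{lower}, \eqref{upper} and Lemma \ref{offset}, we find
\[
|W(\pi)-\Phi(\pi)|\le(\e+C/L)\,\Phi(\pi)+C_{\e,L}\sqrt\Delta .
\]
Taking $L\ge1/\e$ and renaming $\e$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Taking suprema over $\pi$ in Theorem \ref{allscales} gives $|M-\Gamma_*|\le\e\Gamma_*+C_\e\sqrt\Delta$. By \eqref{Phibounds}, $\Gamma_*\le(1+\e)\Gamma^*+C_\e\sqrt\Delta$.

For the converse, let $\mu(\pi)$ be the average of $\pi$ and the uniform measure on $V$. If $\mu'\le e^H\mu$, then $I^\mu_y\le I^{\mu'}_y+H\one_{(0,\Delta)}$. By Lemma \ref{props}, it follows that $\pi\mapsto\Gamma[I_y^{\mu(\pi)}]$ is continuous and bounded above by $\Gamma[I_y^\pi]+2\sqrt\Delta$. Kakutani's fixed point theorem yields a measure $\pi$ supported on the maximisers of $y\mapsto\Gamma[I_y^{\mu(\pi)}]$. For this $\pi$,
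\[
\Gamma^*\le\max_y\Gamma[I_y^{\mu(\pi)}]=\int\Gamma[I_y^{\mu(\pi)}]\,\pi(dy)\le\Gamma_*+2\sqrt\Delta .
\]
These three bounds imply \eqref{maineq} after renaming $\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cover}]
Let $M_0$ and $\Delta_0$ be defined like $M$ and $\Delta$, but with the grounded vertex included. Then $0\le M_0-M\le\sqrt{\Delta_0}$. Zhai \cite[Theorem 1.1]{Zhai}, building on \cite{DLP,Ding}, proved that the random cover time $\tau$ satisfies
\[
\P\Big(\big|\tau-|E|M_0^2\big|\ge|E|\big(\sqrt{\lambda\Delta_0}\,M_0+\lambda\Delta_0\big)\Big)\le Ce^{-c\lambda}\qquad\text{for }\lambda\ge C,
\]
with universal constants. So $|\tc-|E|M_0^2|\le C|E|(\sqrt{\Delta_0}\,M_0+\Delta_0)$. The commute time identity gives $|E|\Delta_0\le\thit$. Now \eqref{covereq} follows from Theorem \ref{main}.

If the graph is vertex-transitive, join every vertex to a new ground by a conductance $\kappa>0$. In this network $G$ has constant diagonal, so $d=R_\kappa/2$, where $R_\kappa$ is its resistance metric. All profiles of the uniform measure equal the profile $I_\kappa$ given by \eqref{transitive} with $R_\kappa$ in place of $R$. Hence $\Gamma^*\le\Gamma[I_\kappa]\le\Gamma_*$, and Theorem \ref{main} applies to $\Gamma[I_\kappa]$. As $\kappa\downarrow0$, we have $R_\kappa\to R$. So the expected maximum tends to $M_0$ by the Sudakov--Fernique inequality, and $\Gamma[I_\kappa]\to\Gamma[I]$ by Lemma \ref{props}(i). This proves the second assertion.

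In the transitive case $\thit=|E|\Delta_0$. Thus $\tc\sim\thit\log n$ if and only if $\Gamma[I]\sim\sqrt{\Delta_0\log n}$. Every admissible $f$ is supported in $(0,\Delta_0/2)$ and has $\int f^2\le2\log n$. So $\int f$ is close to its upper bound $\sqrt{\Delta_0\log n}$ only if $f$ is relatively close in $L^2$ to the constant $f_0=2\sqrt{\log n/\Delta_0}$ on this interval. This forces
\[
I(\alpha\Delta_0/2)\ge(1-\alpha-o(1))\log n\qquad\text{for all }\alpha\in(0,1).
\]
Conversely, if this bound holds, then it holds uniformly in $\alpha$ by monotonicity. For each $\gamma<1$, the function $f_0\one_{(0,\gamma\Delta_0/2)}$ is then eventually admissible.
\end{proof}

\section{The auxiliary process}

From now on we work under the assumptions of Theorem \ref{cox}, and we drop the index $n$ where possible. Let $x_v=\phi_v-m$ and $\NN(z)=\#\{v:x_v\ge z\}$. The convergence of $\EE_n$ implies that $\NN(z)$ is tight for every $z$, and that
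\begin{equation}\label{righttail}
\lim_{z\to\infty}\limsup_{n\to\infty}\P(\NN(z)\ge1)=0 .
\end{equation}
If the network is random, Gaussian computations are made conditionally on it. The aim of this section is the following approximation.

\begin{proposition}\label{aux}
Let $a,\e>0$. For all large $n$ there are a random measure $\nu$ with finite support and a coupling under which $\EE_n$ and $\Pi_\nu$ agree on $(-a,\infty)$ with probability at least $1-\e$.
\end{proposition}

We first show that extremal vertices have variance of order $m$.

\begin{lemma}\label{variance}
For all $c,\e>0$ there is $K\ge2$ such that, for large $n$, with probability at least $1-\e$, every $y$ with $x_y\ge-c$ satisfies $m/K\le G(y,y)\le Km$.
\end{lemma}

\begin{proof}
Choose $u$ and $k$ such that the event $\{\NN(u)=0,\ \NN(-c-1)\le k\}$ has probability at least $1-\e/3$ for large $n$. Let $\Omega_y$ be its intersection with $\{x_y\ge-c\}$, regarded as a set of configurations. Let $h=G_y/G(y,y)$, so that $0\le h\le1=h(y)$. From the Gaussian density,
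\[
\P(\Omega_y+sh)=\E\Big[\one_{\Omega_y}\exp\Big(-\frac{s(\phi_y+s/2)}{G(y,y)}\Big)\Big].
\]
For fixed $s$ and large $n$, we have $m/2\le\phi_y+s/2\le2m$ on $\Omega_y$.

Take $s=-1$. On $\Omega_y-h$ we have $x_y\ge-c-1$ and $\NN(-c-1)\le k$, so $\sum_y\P(\Omega_y-h)\le k$. Hence the sum of $\P(\Omega_y)$ over the $y$ with $G(y,y)<m/K$ is at most $ke^{-K/2}$.

Take $s>0$. On $\Omega_y+sh$ we have $x_y\ge s-c$ and $\NN(s-c)\le k$. Hence the sum of $\P(\Omega_y)$ over the $y$ with $G(y,y)>Km$ is at most $e^{2s/K}k\,\P(\NN(s-c)\ge1)$. Choose first $s$, using \eqref{righttail}, and then $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{aux}]
We prove the statement with $C\e$ in place of $\e$. All estimates are for large $n$.

\emph{Step 1: clusters.} We choose constants in the following order, with all $k_i\ge1$.
\begin{itemize}
\item $u\ge a$ and $k_1$ such that $\P(\NN(u/2)\ge1)\le\e$ and $\P(\NN(-a)>k_1)\le\e$.
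\item $b>a$ such that $p=e^{-(b-a)/u}\le\frac12\wedge\frac\e{k_1}$, and $k_2$ such that $\P(\NN(-b)>k_2)\le\e$.
\item $c=b+k_2(b+u)$, then $k_3$ such that $\P(\NN(-c)>k_3)\le\e$, and $K$ as in Lemma \ref{variance}.
\end{itemize}
Let $U=\{v:x_v\ge-c\}$. Define $\delta_0=1/K$ and $\delta_{j+1}=\delta_j^2/K$. If $|U|\le k_3$, then $G/m$ takes at most $k_3^2$ values on $U\times U$. So there is a deterministic $j\le k_3^2/\e$ such that, with probability at least $1-2\e$, none of these values lies in $[\delta',\delta)=[\delta_{j+1},\delta_j)$. The index $j$ may depend on $n$, but $\delta$ is bounded away from zero.

Let $\Omega$ be the event that this gap occurs, that the conclusion of Lemma \ref{variance} holds, that $\NN(u/2)=0$ and $\NN(-b)\le k_2$, and that the $\phi_v$ are distinct. Then $\P(\Omega)\ge1-5\e$.

Write $v\sim y$ if $G(v,y)\ge\delta m$. The maximum principle gives $G_w\ge G(v,w)\,G_v/G(v,v)$. So on $\Omega$, if $y\sim v\sim w$ in $U$, then $G(y,w)\ge\delta'm$, and the gap forces $y\sim w$. Thus $\sim$ is an equivalence relation on $U$. Define
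\[
h_y=\frac{(G_y\wedge\delta m-\delta'm)_+}{(\delta-\delta')m}.
\]
Then $0\le h_y\le1$. On $\Omega$ we have $h_y(v)=\one_{\{v\sim y\}}$ for $y,v\in U$. By \eqref{trunc},
\begin{equation}\label{smallenergy}
\DD(h_y,h_y)\le\frac4{\delta m}\longrightarrow0 .
\end{equation}

\emph{Step 2: moving the clusters.} Call $y$ a \emph{leader} if $x_y>-b$ and $\phi_y>\phi_v$ for all other $v\sim y$. Let $\phi\in\Omega$, and let $Y$ be its set of leaders. These are the highest points of the classes of $U$ that reach above $-b$, so $|Y|\le k_2$. Put
\[
\chi=\phi-\sum_{y\in Y}x_yh_y,\qquad\phi^s=\chi+\sum_{y\in Y}s_yh_y\quad\text{for }s\in(-b,u]^Y .
\]
In passing from $\phi$ to $\phi^s$, the class of each $y\in Y$ is shifted rigidly by $s_y-x_y$, and the other classes of $U$ do not move. A vertex outside $U$ rises by at most $k_2(b+u)$, so it stays below $m-b$. Consequently every $\phi^s$ has the leader set $Y$. Moreover, the extremal process of $\phi^s$ agrees on $(-b,\infty)$ with
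\begin{equation}\label{auxproc}
\sum_{y\in Y}\sum_j\delta_{s_y+\Lambda^y_j},\qquad\text{where }\Lambda^y=\sum_{v\sim y}\delta_{\chi_v-m}\in\MM_0 .
\end{equation}
Here the vertices outside $U$ contribute nothing above $-b$, by the choice of $c$.

Let $\Omega'\supset\Omega$ be the union of all the boxes $\{\phi^s:s\in(-b,u]^Y\}$ obtained in this way. A configuration in such a box determines $Y$ as its leader set. It then determines $s$ and $\chi$, because $h_y(y')=\one_{\{y=y'\}}$ on $Y$ and $\chi=m$ on $Y$. So distinct boxes are disjoint, and for fixed $Y$ the pair $(\chi,s)$ is a system of affine coordinates. Hence, given $\Omega'$, $Y$ and $\chi$, the vector $s$ has a density on $(-b,u]^Y$ proportional to
\[
\exp\Big(-\sum_y\theta_ys_y-\frac12\sum_{y,y'}s_ys_{y'}\DD(h_y,h_{y'})\Big),\qquad\text{where }\theta_y=\DD(\chi,h_y).
\]
By \eqref{smallenergy}, the quadratic term tends to zero uniformly.

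Sample $(Y,\chi)$, together with the network, under $\P(\cdot\,|\,\Omega')$. Then sample the $s_y$ independently, with densities proportional to $e^{-\theta_ys}$ on $(-b,u]$. We have shown that on $(-b,\infty)$ the process \eqref{auxproc} is within $C\e$ of $\EE_n$ in total variation. In particular,
\begin{equation}\label{inherit}
\P(\exists y:s_y>u/2)\le C\e,\qquad\P\big(\#\{y:s_y>-a\}>k_1\big)\le C\e .
\end{equation}

\emph{Step 3: Poisson approximation.} We argue conditionally on $(Y,\chi)$, and use the following consequence of thinning. If $(F_y)$ and $(F_y')$ are two families of independent events with $\P(F_y)\le C\P(F_y')$, then $\P(\bigcup F_y)\le C\P(\bigcup F_y')$.

Suppose that $\theta_y\le1/u$. Then the density of $s_y$ on $(-a,u/2]$ is at most $e^2$ times its infimum on $(u/2,u]$. So $\P(s_y>-a)\le C\P(s_y>u/2)$. By \eqref{inherit}, deleting all these clusters changes the process on $(-a,\infty)$ with probability at most $C\e$.

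Suppose that $\theta_y>1/u$. We replace $s_y$ by a variable with density $\theta_ye^{-\theta_y(s+b)}$ on $(-b,\infty)$. The two can be coupled to differ with probability $e^{-\theta_y(b+u)}\le2\P(s_y>u/2)$. By \eqref{inherit}, the total cost is again at most $C\e$.

Now $p_y=\P(s_y>-a)=e^{-\theta_y(b-a)}\le p$. Let $\lambda_y=-\log(1-p_y)\le2p$, and consider a Poisson process on $(-a,\infty)$ with intensity $\lambda_y\theta_ye^{-\theta_y(z+a)}dz$. It can be coupled with $s_y$ so that it is empty if $s_y\le-a$, and so that otherwise it equals $\{s_y\}$ except with conditional probability at most $\lambda_y$. By \eqref{inherit}, one of these couplings fails with probability at most $C\e+2pk_1\le C\e$. The resulting process is the restriction to $(-a,\infty)$ of $\Pi_\nu$, with
\[
\nu=\sum_{y:\,\theta_y>1/u}\lambda_ye^{-\theta_ya}\,\delta_{(\theta_y,\Lambda^y)} .\qedhere
\]
\end{proof}

\section{The limiting process}

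\begin{proof}[Proof of Theorem \ref{cox}]
Let $a\to\infty$ and $\e\to0$ slowly with $n$ in Proposition \ref{aux}. We obtain random measures $\nu_n$ such that $\Pi_{\nu_n}$ converges in law to $\EE$. It remains to show that the form \eqref{Pi} survives the limit.

Given $\nu_n$, the number of clusters whose top lies above $z$ is Poisson with mean
\[
L_n(z)=\int e^{-\theta z}\,\nu_n(d\theta,d\Lambda).
\]
Since $(\Pi_{\nu_n})$ is tight in $\MM$, the sequence $L_n(z)$ is tight for each $z$, and $L_n(z)\to0$ in probability as $z\to\infty$, uniformly in $n$. The total mass of $\nu_n$ is $L_n(0)$, and
\[
\nu_n(\theta>K)\le e^{-K}L_n(-1),\qquad\nu_n(\theta<1/K)\le e\,L_n(K).
\]
Next, a cluster with top above $0$ and with $\Lambda([-a,0])>k$ puts more than $k$ atoms in $[-a,\infty)$. Given $\nu_n$, such a cluster exists with probability $1-\exp(-\nu_n(\Lambda([-a,0])>k))$. Hence $\nu_n(\Lambda([-a,0])>k)\to0$ in probability as $k\to\infty$, uniformly in $n$.

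These bounds show that $(\nu_n)$ is tight as a sequence of random finite measures on $(0,\infty)\times\MM_0$. Let $\nu$ be a subsequential limit in law. By Fatou's lemma, $\int e^{a\theta}d\nu<\infty$ for all $a$ almost surely, so $\Pi_\nu$ takes values in $\MM$.

Let $f\ge0$ be bounded and continuous, and zero on $(-\infty,-a]$ for some $a>0$. Then
\[
\E\exp\Big(-\int f\,d\Pi_{\nu_n}\Big)=\E\exp\Big(-\int\Psi_f\,d\nu_n\Big),
\]
where
\[
\Psi_f(\theta,\Lambda)=\int_{-a}^\infty\Big(1-e^{-\sum_jf(z+\Lambda_j)}\Big)\theta e^{-\theta z}\,dz .
\]
The function $\Psi_f$ is continuous and bounded by $e^{a\theta}$. The part of $\int\Psi_f\,d\nu_n$ coming from $\theta>K$ is at most $e^{-K}L_n(-a-1)$. Hence $\int\Psi_f\,d\nu_n$ converges in law to $\int\Psi_f\,d\nu$ along the subsequence. So $\EE$ and $\Pi_\nu$ have the same Laplace functional, and the theorem follows.
\end{proof}

\end{document}
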